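\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calT}{\mathcal T}
\newcommand{\OO}{\mathscr O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\HH}{\mathrm H}
\newcommand{\BB}{\mathrm B}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\ps}{ps}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
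\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{Nm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Shafarevich--Tate groups modulo squares and arithmetic Chern--Simons invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11R34, 14K10, 19G38}
\keywords{Cassels--Tate pairing, theta characteristic, Chern--Simons invariant}

\begin{abstract}
For a principally polarized abelian variety over a number field, we express the order of the Shafarevich--Tate group modulo squares as an arithmetic Chern--Simons invariant of the $\ell$-torsion, for any prime $\ell\equiv\pm3\pmod 8$. This is an analogue of a function field theorem of Abdurrahman and Venkatesh. In dimension at least $3$, we show that this global invariant is not a sum of continuous local terms vanishing at the primes of good reduction.
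\end{abstract}

\maketitle

\section{Introduction}

Our main result, Theorem~\ref{T:reciprocity}, is a reciprocity law for a principally polarized abelian variety $A$ over a global field $K$. It links the $2$-primary part of $\Sha(A)$ to the Galois module $A[\ell]$, where $\ell$ is an \emph{odd} prime and $2\ell\ne0$ in $K$. B.~Poonen and M.~Stoll \cite{PS} showed that the order of $\Sha(A)$, if finite, is $2^{\ps(A)}$ times a square. Here $\ps(A)\in\{0,1\}$ records the Cassels--Tate pairing of the theta characteristic torsor $c\in\HH^1(K,A[2])$ with itself, so it is defined without any finiteness hypothesis. The law is
\begin{equation}\label{E:intro}
 \left(\frac{2^{\ps(A)}}{\ell}\right)=(-1)^{\CS(A[\ell])}.
\end{equation}
On the left is a Legendre symbol. On the right is the arithmetic Chern--Simons invariant, in the sense of M.~Kim \cite{Kim}, attached to a class $a\in\HH^3(\GSp_{2g}(\F_\ell),\Z/2)$.

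Such an invariant requires a trivialization of $a$ at each place $v$, and the theorem supplies these. They depend only on $A/K_v$ and a volume form, and they vary continuously in families. At the finite places $v\nmid2\ell$ where the reduction is good, or semistable of toric rank $1$, we compute them explicitly. At the other places we prove existence and continuity, but we do not obtain a closed formula.

A.~Abdurrahman and A.~Venkatesh \cite{AV} found a formula of this shape for the square class of the central $L$-value of an unramified symplectic local system on a curve over a finite field. They asked for a version over number fields and a version allowing ramification \cite[\S1.3.7]{AV}. Equation~\eqref{E:intro} gives both for principally polarized abelian varieties, with $\Sha(A)$ in the role of the $L$-value. One consequence is that a congruence modulo $3$, or modulo $5$, between two such varieties determines the ratio of the orders of their Shafarevich--Tate groups up to squares and local factors. (See Corollary~\ref{C:congruence}.)

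The law comes from an identity
\begin{equation}\label{E:intro2}
 a(A[\ell])=\tfrac{\ell^2-1}{8}\,\delta c\cup c+\nu\cup\lambda
\end{equation}
in the mod $2$ cohomology of the moduli stack $\calA_g$ over $\Z[1/2\ell]$. Here $\delta$ is a Bockstein map, $\nu$ is the quadratic character of conductor $\ell$, and $\lambda$ is the Hodge class. (See Theorem~\ref{T:identity}.) Its proof uses the cyclicity of the third symplectic $K$-group of $\Z$, together with the self cup product formula of Poonen and E.~Rains \cite{PR}, which describes the normal bundle of the boundary of $\calA_g$ modulo $2$.

For a Jacobian, $\ps(A)$ is a sum of local invariants of the curve \cite[Corollary~12]{PS}, and A.~Morgan \cite[\S1]{Mor} raises the question of a local formula in general. We show in Theorem~\ref{T:nonlocal} that in dimension at least $3$ there is none whose terms are continuous and vanish at the primes of good reduction. So the global term in \eqref{E:intro} cannot be dispensed with.

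\section{Cohomology in degree 3}

Cohomology has coefficients in $\Z/2$ unless others are shown. Schemes and Deligne--Mumford stacks are over $\Z[1/2]$ and carry the \'etale topology, and we identify $\mu_2$ with $\Z/2$. Fix an odd prime $\ell$ and let $R=\Z[1/2\ell]$. Let $\epsilon\in\{0,1\}$ be the parity of $(\ell^2-1)/8$, and let $\nu\in\HH^1(R)$ be the quadratic character of conductor $\ell$.

\subsection{Cocycles and trivializations}\label{S:cocycles}

For a stack $X$, the truncation of $\mathrm R\Gamma(X,\Z/2)$ to degrees $2$ and $3$ defines a Picard groupoid, functorial in $X$. We call its objects \defi{$3$-cocycles}. Their isomorphism classes form $\HH^3(X)$, and each has automorphism group $\HH^2(X)$. A \defi{trivialization} of a $3$-cocycle $\alpha$ is an isomorphism with $0$. For a closed substack $Z$, the group $\HH^3_Z(X)$ classifies $3$-cocycles on $X$ equipped with a trivialization on $X-Z$.

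\begin{remark}
Over a field one may use Galois cochains. A trivialization of $\alpha$ is then a $2$-cochain $t$ with $dt=\alpha$, taken modulo coboundaries.
\end{remark}

Let $F$ be a nonarchimedean local field with valuation ring $\OO_F$ and residue field $k$ of odd characteristic. Since $\HH^2(\OO_F)=\HH^3(\OO_F)=0$, a $3$-cocycle $\alpha$ on $\OO_F$ has a unique trivialization. We call its restriction to $F$ the \defi{integral} trivialization. Any trivialization $t$ over $F$ differs from this one by the class of $(\alpha,t)$ in
\begin{equation}\label{E:residue}
 \HH^2(F)\simeq\HH^3_{\Spec k}(\OO_F)\simeq\HH^1(k)\simeq\Z/2.
\end{equation}

\subsection{Chern--Simons invariants}

Let $\alpha$ be a $3$-cocycle on a global field $K$. It extends to some ring of $S$-integers. Suppose given a trivialization $t_v$ over each completion $K_v$, integral for almost all $v$. Since $\HH^3(K)$ injects into $\prod_v\HH^3(K_v)$, there is a trivialization $e$ over $K$. Following \cite{Kim,CKKPY}, define
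\[
 \CS(\alpha;(t_v))=\sum_v\inv_v(t_v-e)\in\Z/2.
\]
The sum is finite, and it is independent of $e$ by the reciprocity law for the Brauer group. It is additive in the pair $(\alpha,(t_v))$ and invariant under isomorphisms of pairs. It vanishes if the $t_v$ come from a trivialization over $K$.

\subsection{Finite symplectic groups}

For $g\ge1$, the group $\Sp_{2g}(\F_\ell)$ has $\HH^1=\HH^2=0$ and $\HH^3=\Z/2$, and restriction to $\SL_2(\F_\ell)$ is bijective on $\HH^3$ \cite{FP}. The multiplier $\GSp_{2g}(\F_\ell)\to\F_\ell^\times$ has the section $u\mapsto\diag(uI,I)$. By the Hochschild--Serre spectral sequence, the multiplier is bijective on $\HH^1$ and $\HH^2$, and there is a unique nonzero class
\[
 a\in\HH^3(\GSp_{2g}(\F_\ell))
\]
that vanishes on the section. Fix a cocycle representing it.

A local system $V$ of $\F_\ell$-vector spaces on a stack $X$ over $R$, with a perfect alternating pairing into $\mu_\ell$, now gives a $3$-cocycle $a(V)$ on $X$. We have $a(V\oplus V')=a(V)+a(V')$ in $\HH^3(X)$, since the universal case can be checked on the two symplectic groups and the section. Over $\R$ the class of $a(V)$ is $0$, since complex conjugation is conjugate to an element of the section.

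\begin{lemma}\label{L:twist a}
Let $V$ have rank $2g$, and let $V^\chi$ be its twist by the tautological character $\chi$ on $X\times\BB(\Z/2)$. The coefficient of $\chi^2$ in $a(V^\chi)\in\HH^*(X)[\chi]$ is $g\nu$.
\end{lemma}

\begin{proof}
The universal coefficient lies in $\HH^1(\GSp_{2g}(\F_\ell))$, so it can be computed on the section. By additivity we may assume that $g=1$. Let $x$ and $y$ be the nonzero elements of $\HH^1(\F_\ell^\times)$ and $\HH^2(\F_\ell^\times)$. The restriction of $a$ to the diagonal subgroup of $\GL_2(\F_\ell)$ is symmetric and vanishes on each factor. It is nonzero, because the diagonal subgroup detects mod $2$ cohomology \cite{Qui}. So it is $x_1y_2+y_1x_2$.

Both $x$ and $y$ are additive under multiplication, the latter because it is the Chern class of a character. On $\{\pm1\}$ they restrict to some $x'\in\{0,\chi\}$ and to $\chi^2$. So the pullback of $a$ by $(u,z)\mapsto\diag(uz,z)$ to $\F_\ell^\times\times\{\pm1\}$ is
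\[
 (x+x')\chi^2+(y+\chi^2)x'=x\chi^2+yx'.
\]
Finally, $x$ pulls back to $\nu$ on $X$.
\end{proof}

The next lemma is the source of the exponent $\epsilon$. Let $P$ be a sphere with three open discs removed.

\begin{lemma}\label{L:Seifert}
Let $M$ be a closed $3$-orbifold with isotropy groups of odd order, obtained by attaching connected pieces $M_1,M_2,M_3$ to the boundary tori of $P\times S^1$. Let $\pi_1(M)\to\SL_2(\F_\ell)$ be a homomorphism sending $S^1$ to $-1$. Suppose that $\pi_1(\partial M_i)$ and $\pi_1(M_i)$ have the same image $H_i$, and that $H_i$ is cyclic, with $\#H_1=4$ and $\#H_2\equiv\#H_3\equiv2\pmod4$. Then $a$ takes the value $\epsilon$ on the mod $2$ fundamental class $[M]$.
\end{lemma}

\begin{proof}
Let $G=\SL_2(\F_\ell)$, and take homology modulo $2$. A Sylow $2$-subgroup $Q$ of $G$ is a generalized quaternion group, so it acts freely on $S^3$. For a proper subgroup $H$ of $Q$, the covering $S^3/H\to S^3/Q$ has even degree, so $\HH_3(H)\to\HH_3(Q)$ is $0$. Thus $a$ is nonzero on a subgroup of $G$ if and only if the subgroup has odd index.

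Let $\calH$ be the family of cyclic subgroups containing $-1$. They have even index, so $\HH_3(G)$ injects into the relative group $\HH_3(G,\calH)$. The image of $[M]$ there is the product of $[P]\in\HH_2(G,\calH)$ with the central loop $-1$. Since $\HH_2(G)=0$, the class $[P]$ is determined by its boundary in $\bigoplus_{H\in\calH}\HH_1(H)$. Change the product structure of $P\times S^1$ so that the second and third boundary circles of $P$ map to elements of odd order. Then the boundary of $[P]$ is the generator of $\HH_1(H_1)$. All cyclic subgroups of order $4$ are conjugate, so the image of $[M]$ in $\HH_3(G)$ is the same for all $M$ as in the statement.

The unit group $T$ of the Hurwitz order has order $24$ and embeds in $G$. The manifold $S^3/T$ has a Seifert fibration with three exceptional fibers, whose classes have orders $4,6,6$, and with general fiber $-1$. So we may take $M=S^3/T$, whose class generates $\HH_3(T)$. The index of $T$ is $\ell(\ell^2-1)/24$, which has parity $\epsilon$.
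\end{proof}

\section{Moduli of abelian varieties}

From now on, abelian varieties and abelian schemes are principally polarized. Let $E_0$ be the elliptic curve $y^2=x^3-x$ over $\Z[1/2]$.

\subsection{The class attached to the theta characteristic torsor}

Let $A\to X$ be an abelian scheme. The quadratic forms $A[2]\to\Z/2$ refining the Weil pairing form a torsor $\calT$ under $A[2]$. Its class $c$ is the class $c_\lambda$ of \cite{PR}. For $x\in\HH^1(X,A[2])$ we have
\begin{equation}\label{E:self cup}
 x\cup x=x\cup c\quad\text{in }\HH^2(X).
\end{equation}
This is \cite[Theorem~3.4]{PR}, where the coefficients are $\mathbb G_m$. It holds with $\Z/2$ too: in the universal case of a finite group, if the cocycle $c$ is defined by a form $q$, then the coboundary of $q\circ x$ is $x\cup x+c\cup x$.

Let $\delta$ be the connecting map of $0\to A[2]\to A[4]\to A[2]\to0$. Representing $\delta c$ by the gerbe of lifts of $\calT$, we obtain a $3$-cocycle
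\[
 \omega(A)=\delta c\cup c.
\]
A lift of $\calT$ to a torsor under $A[4]$ trivializes $\omega(A)$. The class of $\omega$ is additive in products. It vanishes for elliptic curves, because the form taking the value $1$ at all nonzero points is a section of $\calT$.

A quadratic twist $A^\chi$ has the same $2$-torsion and the same $\calT$ as $A$, and its connecting map is $x\mapsto\delta x+\chi\cup x$. This gives a natural isomorphism
\begin{equation}\label{E:twist omega}
 \omega(A^\chi)\simeq\omega(A)+\chi\cup c\cup c.
\end{equation}

\subsection{Degenerations of rank 1}\label{S:boundary}

Let $\calA_g$ be the moduli stack over $R$ of abelian schemes of dimension $g$. Let $j\colon\calA_g\to\calA_g'$ be Mumford's partial compactification, the locus of toric rank at most $1$ in any toroidal compactification. We use the following facts from \cite[Chapters~III and~IV]{FC}; see also \cite[\S1]{Mum}.
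\begin{enumerate}
\item The stack $\calA_g'$ is smooth over $R$, and the universal abelian scheme $A$ extends to a semiabelian scheme $G$. The boundary $i\colon\Delta\to\calA_g'$ is a smooth divisor. The monodromy around it is the transvection in a primitive vector, and $G[2^n]=j_*A[2^n]$.
\item The stack $\Delta$ classifies triples $(Y,B,b)$. Here $Y$ is the character group of the toric part of $G$, a local system of rank $1$; the abelian part is $B$; and $b$ is the section of $\Hom(Y,B)$ that defines the extension.
\item The normal bundle of $\Delta$ is, up to inversion, the pullback of the Poincar\'e bundle by $(b,b)$.
\item Let $F$ be a local field of residue characteristic prime to $2\ell$. A semistable abelian variety over $F$ of toric rank at most $1$ defines a point of $\calA_g'(\OO_F)$, and $G$ pulls back to the identity component of its N\'eron model. If the toric rank is $1$, the intersection multiplicity with $\Delta$ is the number of geometric components of the special fiber.
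\end{enumerate}
Let $s\in\HH^1(\Delta)$ be the class of $Y$, so that $\Hom(Y,B)=B^s$. Sending $(Y,B,b)$ to $((B^s,b),Y)$ identifies $\Delta$ with $\calB\times\BB(\Z/2)$, where $\calB$ is the universal abelian scheme over $\calA_{g-1}$. Let $i_*s\in\HH^3_\Delta(\calA_g')$ be the Gysin image of $s$. Let $\lambda\in\HH^2(\calA_g')$ be the class of the line bundle of invariant $g$-forms on $G$.

Both $\omega(A)$ and $a(A[\ell])$ extend to $\calA_g'$. A transvection fixes the quadratic forms that take the value $1$ on its vector, so $j_*\calT$ is a torsor under $G[2]$. The sequence $0\to G[2]\to G[4]\to G[2]\to0$ is exact, and the Weil pairing extends to $G[2]$. So the formula $\delta c\cup c$ defines a $3$-cocycle $\omega'$ on $\calA_g'$.

The inertia along $\Delta$ acts on $A[\ell]$ through a group of order $\ell$. So $A[\ell]$ extends to a local system on the stack of $\ell$th roots of $\Delta$. Since $\ell$ is odd, that stack has the same mod $2$ cohomology as $\calA_g'$. Thus $a(A[\ell])$ extends to a $3$-cocycle $a'$ on $\calA_g'$.

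\subsection{Restriction to the boundary}

Call a class in $\HH^3(\calA_g')$ \defi{basic} if its restriction to $\Delta$ is a pullback under the map $(Y,B,b)\mapsto(Y,B)$. Let $x\in\HH^1(\Delta,B[2])$ be the Kummer class of $b$. In this subsection $c$ and $\delta$ refer to $B$.

On the square of an abelian scheme, a class in $\HH^2$ that vanishes on both axes is determined by its restriction to the geometric fibers, by the K\"unneth formula. So the class of the Poincar\'e bundle is $x_1\cup x_2$, where $x_1,x_2$ are the two tautological Kummer classes. By \eqref{E:self cup}, the class of the normal bundle of $\Delta$ is
\begin{equation}\label{E:N}
 N=x\cup x=x\cup c.
\end{equation}
It comes from $\calB$, and it vanishes on the section $b=0$.

\begin{lemma}\label{L:basic}
The classes $a'$, $\nu\cup\lambda$, and $\omega'+i_*s$ are basic.
\end{lemma}

\begin{proof}
Let $T$ be the toric part of $G|_\Delta$. Over the boundary of the root stack, $T[\ell]$ is a line in the extension of $A[\ell]$, and $T[\ell]^\perp/T[\ell]=B[\ell]$. The stabilizer of a line has unipotent radical of odd order, so $a'|_\Delta$ is pulled back from the Levi quotient. Hence $a'$ is basic. So is $\nu\cup\lambda$, since the line bundle defining $\lambda$ restricts to the tensor product of the corresponding bundles for $T$ and $B$.

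The pairing on $G[2]|_\Delta$ factors through $B[2]$, and $G\to B$ respects the connecting maps. So $\omega'|_\Delta=\delta c'\cup c'$, where $c'\in\HH^1(\Delta,B[2])$ is the image of $j_*\calT$. Restricting forms to $G[2]$ identifies $c'$ with the torsor of quadratic refinements on $G[2]$ that are nonzero on $T[2]$. Such a form is locally the sum of a refinement on $B[2]$ and a retraction $G[2]\to T[2]$. The torsor of retractions has class $x$, so $c'=c+x$.

Since $x$ lifts to $B^s[4]$, we have $\delta x=s\cup x$. By \eqref{E:N}, it follows that $\delta x\cup c=\delta x\cup x=s\cup N$. Next, $N$ is the class of a line bundle, so it lifts to $\HH^2(\Delta,\mu_4)$. The Leibniz rule for the Bockstein of $x\cup c$ then gives $\delta c\cup x=\delta x\cup c$. Therefore
\[
 \omega'|_\Delta=\delta(c+x)\cup(c+x)=\omega(B)+s\cup N.
\]
On the other hand, $(i_*s)|_\Delta=s\cup N$.
\end{proof}

We need to know the cohomology of $\calA_{g,\C}$, which is that of $\Sp_{2g}(\Z)$, in low degrees.

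\begin{lemma}\label{L:stable}
For large $g$, we have $\HH^1(\calA_{g,\C})=0$, $\HH^2(\calA_{g,\C})=(\Z/2)\lambda$, and $\#\HH^3(\calA_{g,\C})\le2$.
\end{lemma}

\begin{proof}
The space $\BB\Sp(\Z)^+$ is simply connected, with $\pi_2=\Z$ and $\pi_3$ cyclic \cite[\S3.2]{CDH}; this computation builds on \cite{BK}. By the Hurewicz theorem, its integral homology is $\Z$ in degree $2$ and cyclic in degree $3$. Now use homological stability \cite{Cha} and universal coefficients. The class $\lambda$ is nonzero because it is nonzero on $\calA_{1,\C}$.
\end{proof}

\begin{lemma}\label{L:rigid}
Let $g$ be large.
\begin{enumerate}[\upshape(a)]
\item A basic class in $\HH^3(\calA'_{g,\C})$ that vanishes on $\calA_{g,\C}$ is $0$.
\item If $\omega\ne0$ in $\HH^3(\calA_{g-1,\C})$, then the same holds over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In either case, the class is $i_*r$ for some $r\in\HH^1(\Delta)$, by purity. Its restriction $r\cup N$ to $\Delta$ does not depend on $b$ and vanishes on the section $b=0$, so $r\cup N=0$. The group $\Z^{2g-2}\rtimes\Sp_{2g-2}(\Z)$ is perfect, so $r=r_0+r_1s$ with $r_1\in\Z/2$, where $r_0=0$ in case~(a) and $r_0\in\HH^1(\Q)$ in case~(b). Since $\HH^*(\Delta)=\HH^*(\calB)[s]$, we get $r_1N=0$ and $r_0\cup N=0$ on $\calB$.

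(a) The Leray spectral sequence and the zero section show that
\begin{equation}\label{E:Leray}
 \HH^2(\calA_{g-1,\C})\oplus\HH^1(\calA_{g-1,\C},B[2])\to\HH^2(\calB_\C),\qquad(u,y)\mapsto u+x\cup y,
\end{equation}
is injective, with image the group of classes vanishing on the fibers. We have $c\ne0$, since $\Sp_{2g-2}(\F_2)$ fixes no quadratic refinement. So $N=x\cup c$ is nonzero, and $r_1=0$.

(b) Again $r_1=0$. We claim that \eqref{E:Leray} is surjective. If not, some $\theta\in\HH^2(\calB_\C)$ restricts on the fibers to the class of the polarization, the only nonzero invariant class. We may assume that $\theta$ vanishes on the zero section. If $m$ is the group law, then $m^*\theta+p_1^*\theta+p_2^*\theta=x_1\cup x_2$, because both sides vanish on the axes and agree on the fibers. Restricting to the antidiagonal gives $\theta+[-1]^*\theta=N$. But $(B,b)\simeq(B,-b)$, so $[-1]$ is isomorphic to the identity of the stack $\calB$. Hence $N=0$, a contradiction.

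So $(u,y)\mapsto\delta y\cup c$ defines a homomorphism $\HH^2(\calB_{\overline\Q})\to\HH^3(\calA_{g-1,\overline\Q})=\Z/2$. It is Galois invariant and sends $N$ to $\omega\ne0$. Thus $N$ spans a direct summand of the Galois module $\HH^2(\calB_{\overline\Q})$. The image of $r_0\cup N$ in $\HH^1(\Q,\HH^2(\calB_{\overline\Q}))$ is $0$, so $r_0=0$.
\end{proof}

\subsection{Comparison of the two classes}

\begin{theorem}\label{T:identity}
For every $g\ge1$, we have
\[
 a'=\epsilon\,(\omega'+i_*s)+\nu\cup\lambda\quad\text{in }\HH^3(\calA_g').
\]
\end{theorem}

\begin{proof}
Recall that $\HH^3(R)\simeq\HH^3(\R)$. So the classes $a$, $\omega$, and $\lambda$ all vanish for $E_0$. Every term of the identity is therefore compatible with the map $\calA_g'\to\calA_{g+1}'$ given by the product with $E_0$, and we may assume that $g$ is large.

We first work over $\C$. Weierstrass coefficients give $\calA'_{1,\C}=[(\C^2-0)/\C^\times]$, with weights $4$ and $6$. This yields a map $S^3\to\calA_{1,\C}'\to\calA_{g,\C}'$. The general circle orbit in $S^3$ has monodromy $-1$, and the two coordinate circles have monodromy of orders $4$ and $6$. The preimage of $\Delta$ is one general orbit, along which the intersection is transverse. We claim that
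\begin{equation}\label{E:values}
 \omega'[S^3]=0,\qquad(i_*s)[S^3]=1,\qquad a'[S^3]=\epsilon.
\end{equation}
The first equality holds because $j_*\calT$ has a section on $\calA_1'$. The second holds because $-1$ acts nontrivially on $Y$. For the third, apply Lemma~\ref{L:Seifert} to the orbifold obtained from $S^3$ by giving the preimage of $\Delta$ isotropy $\Z/\ell$; the groups $H_i$ have orders $4$, $6$, and $2\ell$.

If $\omega$ vanished on $\calA_{g,\C}$, then Lemmas~\ref{L:basic} and~\ref{L:rigid}(a) would give $\omega'+i_*s=0$, contradicting \eqref{E:values}. So $\HH^3(\calA_{g,\C})=(\Z/2)\omega$ for all large $g$, by Lemma~\ref{L:stable}. Write $a(A[\ell])=\epsilon'\omega$ on $\calA_{g,\C}$. The same two lemmas give $a'=\epsilon'(\omega'+i_*s)$ on $\calA'_{g,\C}$, and \eqref{E:values} gives $\epsilon'=\epsilon$.

Now work over $R$, with $g$ large and odd. Let $D$ be the difference of the two sides of the identity. The cohomology sheaves of $\calA_g\to\Spec R$ are locally constant and commute with base change, because the level $4$ cover has a smooth compactification with relative normal crossings boundary \cite[Theorem~IV.6.7]{FC}. Since $D$ vanishes over $\C$, Lemma~\ref{L:stable} and the Leray spectral sequence give
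\[
 D|_{\calA_g}=\xi\cup\lambda+\beta,\qquad\xi\in\HH^1(R),\quad\beta\in\HH^3(R).
\]
Evaluating at $E_0^g$ gives $\beta=0$.

Pull back by the twisting map $\calA_g\times\BB(\Z/2)\to\calA_g$, and compare coefficients of $\chi^2$. The coefficient is $\nu$ for $a$, by Lemma~\ref{L:twist a}. It is $0$ for $\omega$, by \eqref{E:twist omega}. It is $1$ for $\lambda$, because $-1$ acts on $g$-forms by $-1$. Hence $\xi=\nu+\nu=0$. So $D$ vanishes on $\calA_g$, and Lemmas~\ref{L:basic} and~\ref{L:rigid}(b) give $D=0$.
\end{proof}

\begin{remark}
The connection between low-degree cohomology of moduli spaces and the square class of $\#\Sha$ was pointed out in \cite[\S1.3.5]{AV}, where it is noted that the corresponding Chern class vanishes on the complex moduli stack of smooth curves. The proof above shows that on $\calA_{g,\C}$, for large $g$, the class $a$ is nonzero exactly when $\ell\equiv\pm3\pmod8$.
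\end{remark}

\section{Abelian varieties over global fields}

In this section, local and global fields have characteristic not dividing $2\ell$.

\subsection{The Cassels--Tate pairing}

Let $A$ be an abelian variety over a local field $F$. The image of $c$ in $\HH^1(F,A)$ is $0$ \cite[Lemma~1]{PS}. So there are a point $P\in A(F)$ and an isomorphism $\calT\simeq[2]^{-1}P$. The torsor $[4]^{-1}P$ lifts $\calT$, and gives a trivialization $\kappa(A)$ of $\omega(A)$.

\begin{lemma}\label{L:kappa}\hfill
\begin{enumerate}[\upshape(a)]
\item The trivialization $\kappa(A)$ is independent of the choices.
\item If $A$ comes from $\calA_g'(\OO_F)$, then $\kappa(A)$ is the integral trivialization of $\omega'$.
\item Let $A\to X$ be an abelian scheme over a smooth $F$-variety. Each point of $X(F)$ lifts to an $F$-point of an \'etale $X$-scheme $U$ on which $\omega(A)$ has a trivialization specializing to $\kappa(A_u)$ at every $u\in U(F)$.
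\end{enumerate}
\end{lemma}

\begin{proof}
(a) Two such lifts differ by a class $y\in\HH^1(F,A[2])$ that dies in $\HH^1(F,A)$. The trivializations differ by $y\cup c$, which is $0$ because the image of the Kummer map is isotropic.

(b) By Lang's theorem, $\HH^1(\OO_F,G)=0$. So we may choose $P\in G(\OO_F)$, and choose the isomorphism and the lift over $\OO_F$.

(c) The point $P$ and the isomorphism extend to an \'etale neighborhood.
\end{proof}

Now let $A$ be an abelian variety over a global field $K$. Then $c$ maps into $\Sha(A)$. Define $\ps(A)\in\Z/2$ by $\langle c,c\rangle=\ps(A)/2\in\Q/\Z$, where $\langle\;,\;\rangle$ is the Cassels--Tate pairing. By \cite[Theorem~8]{PS}, the quotient of $\Sha(A)[2^\infty]$ by its maximal divisible subgroup has square order if and only if $\ps(A)=0$.

\begin{proposition}\label{P:CT}
We have $\ps(A)=\CS(\omega(A);(\kappa(A_{K_v})))$.
\end{proposition}

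\begin{proof}
Lift a cocycle $c$ to a cochain $\tilde c$ with values in $A[4]$, and choose $e$ with $de=d\tilde c\cup c$. For each $v$, choose a Kummer cocycle $\tilde c_v$ with values in $A[4]$ that lifts $c$. Then $\kappa(A_{K_v})$ is the cochain $(\tilde c-\tilde c_v)\cup c$. So the right hand side is $\sum_v\inv_v((\tilde c-\tilde c_v)\cup c-e)$. This is the Weil pairing definition of $\langle c,c\rangle$ \cite[\S12.2]{PS}.
\end{proof}

A related interpretation of the Cassels--Tate pairing is developed in \cite{PP}.

\subsection{The reciprocity law}

Let $A$ be a semistable abelian variety over a local field $F$ of residue characteristic prime to $2\ell$. Divide the absolute Galois group by the kernel of the action of inertia on $A[\ell]$. The quotient is an extension of $\widehat\Z$ by a group of odd order, so it has $\HH^2=\HH^3=0$. Hence $a(A[\ell])$ has a unique trivialization $t^\ur$ inflated from this quotient. It depends only on $A[\ell]$.

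Let $m(A)=1$ if the toric part of the special fiber of the N\'eron model is a nonsplit torus of rank $1$ and the number of geometric components is odd. Let $m(A)=0$ otherwise. A \defi{volume form} on an abelian variety is a nonzero invariant differential $\eta$ of top degree. Write $v(\eta)$ for its valuation relative to the N\'eron model.

\begin{theorem}\label{T:reciprocity}
To each abelian variety $A$ with a volume form $\eta$ over a local field $F$, one can attach a trivialization $t(A,\eta)$ of $a(A[\ell])$, compatibly with isomorphisms, so that the following hold.
\begin{enumerate}[\upshape(a)]
\item The trivialization is locally constant in families. That is, given a family $(A,\eta)$ over a smooth $F$-variety $X$, each point of $X(F)$ lifts to an $F$-point of an \'etale $X$-scheme $U$ on which $A[\ell]$ is pulled back from $F$ and $t(A_u,\eta_u)$ is independent of $u\in U(F)$.
\item If $F$ has residue characteristic prime to $2\ell$, and $A$ is semistable of toric rank at most $1$, then
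\[
 \inv\bigl(t(A,\eta)-t^\ur\bigr)=\epsilon\,m(A)+v(\eta)\,\nu(\Frob).
\]
\item For every $(A,\eta)$ over a global field $K$,
\[
 \CS\bigl(a(A[\ell]);(t(A_{K_v},\eta))\bigr)=\epsilon\,\ps(A).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Represent $i_*s\in\HH^3_\Delta(\calA_g')$ by a $3$-cocycle $\sigma$ with a trivialization $\sigma_0$ on $\calA_g$. Represent $\lambda$ by the gerbe of square roots of its line bundle, so that a volume form trivializes $\nu\cup\lambda$. By Theorem~\ref{T:identity}, we can fix for each $g$ an isomorphism of $3$-cocycles
\[
 \Phi\colon a'\simeq\epsilon\,(\omega'+\sigma)+\nu\cup\lambda
\]
on $\calA_g'$. Given $(A,\eta)$ over $F$, the three terms on the right are trivialized by $\kappa(A)$, $\sigma_0$, and $\eta$. Let $t(A,\eta)$ be the trivialization that corresponds to these under $\Phi$.

(a) By Lemma~\ref{L:kappa}(c), the $t(A_u,\eta_u)$ are specializations of one trivialization over an \'etale neighborhood $U$. We may assume that $A[\ell]$ is constant on $U$. That trivialization then differs from the constant one by a class in $\HH^2(U)$ that vanishes at the given point. Such a class vanishes on the henselization, hence on a smaller neighborhood.

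(b) Pull $\Phi$ back to $\OO_F$; it respects integral trivializations. The integral trivialization of $a'$ is $t^\ur$, since both extend to the $\ell$th root stack of $\Spec\OO_F$ at its closed point, which has $\HH^2=0$. The integral trivialization of $\omega'$ is $\kappa(A)$, by Lemma~\ref{L:kappa}(b). By \eqref{E:residue}, $\sigma_0$ differs from the integral trivialization of $\sigma$ by $n\,s(\Frob)=m(A)$, where $n$ is the intersection multiplicity with $\Delta$. In the same way, the trivialization given by $\eta$ differs from the integral one by $v(\eta)\,\nu(\Frob)$.

(c) Pull $\Phi$ back to $K$. The trivializations of $\sigma$ and $\nu\cup\lambda$ are global, so they contribute $0$. Now apply Proposition~\ref{P:CT}.
\end{proof}

Since $\left(\frac2\ell\right)=(-1)^\epsilon$, part~(c) is \eqref{E:intro}. Combining it with part~(b) gives the following.

\begin{corollary}\label{C:explicit}
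Let $(A,\eta)$ be defined over a global field $K$. Let $S$ be a finite set of places containing those dividing $2\ell\infty$, outside which $A$ is semistable of toric rank at most $1$. Let $\CS_S(A[\ell])$ be the invariant formed with $t(A_{K_v},\eta)$ for $v\in S$ and with $t^\ur$ for $v\notin S$. If $q_v$ is the size of the residue field at $v$, then
\[
 (-1)^{\CS_S(A[\ell])}=\left(\frac{2^{\ps(A)}}{\ell}\right)\prod_{v\notin S}\left(\frac{2}{\ell}\right)^{m(A_{K_v})}\left(\frac{q_v}{\ell}\right)^{v(\eta)}.
\]
\end{corollary}

Subtracting two instances of part~(c) eliminates the global trivialization:

\begin{corollary}\label{C:congruence}
Suppose that $\ell\equiv\pm3\pmod8$. Given $(A,\eta)$ and $(A',\eta')$ over $K$, and a symplectic isomorphism of Galois modules $A[\ell]\simeq A'[\ell]$, we have
\[
 \ps(A)+\ps(A')=\sum_v\inv_v\bigl(t(A_{K_v},\eta)-t(A'_{K_v},\eta')\bigr).
\]
\end{corollary}

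\begin{remark}
The theorem of \cite{AV} applies to local systems that need not come from abelian varieties. It assumes, among other things, that they are unramified and geometrically surjective, and that the coefficient field has order $\pm1$ modulo $8$. As explained in \cite[\S1.3.2]{AV}, the last condition leaves the $L$-value of a compatible system undetermined by a factor of $2$. The factor $2^{\ps(A)}$ is of exactly this kind. Over a function field, $S$ may be empty in Corollary~\ref{C:explicit}, and then every term is explicit.
\end{remark}

\begin{example}
Let $E$ be $y^2=x^3+ux+w$ over $\Q$, let $\eta=dx/y$, and let $S=\{2,3,\ell,\infty\}$. Suppose that $u$ and $w$ are integers with no common prime factor outside $S$. Let $n$ be the part of $|4u^3+27w^2|$ prime to $6\ell$. At a prime $p\mid n$, the reduction is multiplicative, and it is split if and only if $6w$ is a square modulo $p$. Since $\ps(E)=0$, Corollary~\ref{C:explicit} gives
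\[
 (-1)^{\CS_S(E[\ell])}=\left(\frac{6w}{n}\right)^{\epsilon}.
\]
As $(u,w)$ varies in a small $S$-adic neighborhood, the local data at $S$ are constant. So the Chern--Simons invariants of these representations into $\GL_2(\F_\ell)$ are Jacobi symbols if $\ell\equiv\pm3\pmod8$, and vanish otherwise.
\end{example}

\subsection{Quadratic twists}

The next lemma restates \cite[Theorem~1.4]{Mor} with the continuity that we need.

\begin{lemma}\label{L:Morgan}
For an abelian variety $A$ and a quadratic character $\chi$ over a local field of characteristic $0$, there is an element $h(A,\chi)\in\Z/2$ such that:
\begin{enumerate}[\upshape(a)]
\item Over a number field, $\ps(A)+\ps(A^\chi)=\sum_vh(A_{K_v},\chi_v)$.
\item The element $h(A,\chi)$ is locally constant as $A$ varies in a family over a smooth variety.
\item It vanishes if $\chi$ is trivial. It also vanishes if the residue characteristic exceeds $3$, the reduction is good, and $\chi$ is unramified.
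\item For an elliptic curve $E$, we have $h(E^3,\chi)=\inv(\chi\cup\disc E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Morgan \cite[\S3]{Mor} constructs a canonical $1$-cochain $f$ on $\Sp_{2g}(\F_2)$ with $df=c\cup c$. If the cocycle $c$ is defined by a form $q$, then $f$ restricts to the Dickson homomorphism on $\mathrm O(q)$. Using \eqref{E:twist omega}, put
\[
 h(A,\chi)=\inv\bigl(\kappa(A^\chi)-\kappa(A)-\chi\cup f\bigr).
\]
Then (a) follows from Proposition~\ref{P:CT}, and (b) and (c) follow from Lemma~\ref{L:kappa}, with $\ell=3$. For $E^3$ there is an invariant $q$, for which both cochains $\kappa$ are $0$. The Dickson homomorphism on $E[2]^3$ is the cube of the sign character of $\GL_2(\F_2)$, which corresponds to $\disc E$.
\end{proof}

\subsection{Continuous local formulas}

\begin{definition}
Let $K$ be a number field. A \defi{continuous local formula} in dimension $g$ assigns an element $d(A)\in\Z/2$ to each $g$-dimensional abelian variety $A$ over each finite extension $F$ of each $K_v$, depending only on the isomorphism class of $(F,A)$ over $K_v$, such that:
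\begin{enumerate}[\upshape(i)]
\item The function $d$ is locally constant in families over smooth $F$-varieties.
\item For all but finitely many $v$, we have $d(A)=0$ whenever $A$ has good reduction.
\item For every finite extension $L/K$ and every $A$ over $L$, we have $\ps(A)=\sum_wd(A_{L_w})$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:nonlocal}
If $g\ge3$, then no number field admits a continuous local formula in dimension $g$.
\end{theorem}

\begin{proof}
Suppose that $d$ is one. Replacing $d(A)$ by $d(A\times E_0^{g-3})$ and enlarging $K$, we may assume that $g=3$ and that $K$ is totally imaginary. Then $d$ is constant at each archimedean place. Let $S$ consist of the primes dividing $6$ and the exceptional primes in (ii).

We construct closed points by an interpolation device in the style of Salberger \cite{Sal}. For a finite set $\Sigma$ of primes, the ring $\OO_\Sigma$ of $\Sigma$-integers is dense in $\prod_{v\in\Sigma}K_v$. Division with remainder therefore gives the following.
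\begin{enumerate}
\item[$(*)$] Let $D\in\OO_\Sigma[T]$ have unit leading coefficient, and let $\alpha\in\OO_\Sigma[T]/(D)$. For $v\in\Sigma$, let $P_v\in K_v[T]$ have degree $n>\deg D$ and satisfy $P_v\equiv\alpha\pmod D$. Then there is $P\in\OO_\Sigma[T]$ of degree $n$, arbitrarily close to each $P_v$, with $P\equiv\alpha\pmod D$. If all $P_v$ are monic, then $P$ may be taken monic.
\end{enumerate}
Given a family over the locus $D\ne0$ and a separable $P$ prime to $D$, we can sum a locally constant invariant over the places of $K[T]/(P)$ above $v$. By Krasner's lemma, the sum is locally constant in $P\in K_v[T]$. It is unchanged by scaling $P$. All interpolating polynomials below are chosen to be separable.

\smallskip
\emph{Step 1.} Let $\pp\notin S$, let $E$ be an elliptic curve over $K_\pp$, and let $E'$ be its unramified quadratic twist. We show that
\begin{equation}\label{E:step1}
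 d(E'^3)+d(E^3)=v_\pp(\disc E)\bmod2.
\end{equation}
Choose a quadratic character $\chi$ of $K$ for which $\pp$ is inert, and a second inert prime $\rr$. For local $A$, put $u(A)=d(A)+d(A^\chi)+h(A,\chi)$. By Lemma~\ref{L:Morgan}, $u$ is locally constant, and its sum over all places is $0$ for every global $A$. It vanishes where $\chi$ is trivial. Outside $S$, it also vanishes where $\chi$ is unramified and $A$ has good reduction. We must show that $u(E^3)=0$.

The variety $E^3$ is the Jacobian of a stable curve, a projective line with three copies of $E$ attached. Deforming it, we find a smooth plane quartic $f_0$ over $K_\pp$ with $u(\Jac f_0)=u(E^3)$. By Hilbert irreducibility with weak approximation, we may take $f_0$ over $K$, together with a quartic form $f_1$ such that $f_0+f_1$ has smooth reduction at $\pp$ and
\[
 D(T)=\disc(f_0+Tf_1)
\]
is irreducible of degree $27$. Let $\theta$ be a root of $D$. Let $\Sigma$ contain $S$, $\pp$, $\rr$, and the primes ramified in $\chi$. Enlarge it so that $f_0,f_1$ are $\Sigma$-integral and the leading coefficient and discriminant of $D$ are $\Sigma$-units. We use the family $\Jac(f_0+Tf_1)$.

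By $(*)$, there is a monic $P_1\equiv1\pmod D$ with $P_1(0)\ne0$, having a root $\tau\in K_\pp$ so close to $1$ that $u$ vanishes at $\tau$. Put
\[
 P_\pp=\frac{T\,P_1}{T-\tau},\qquad P_\rr=\varpi^kP_1,\qquad P_v=P_1\text{ for the other }v\in\Sigma,
\]
where $\varpi$ is a uniformizer at $\rr$. Since $27$ is odd, we can choose $k$ so that $\sum_{v\in\Sigma}\chi_v(\Nm P_v(\theta))=0$.

By Dirichlet's theorem for $K(\theta)$, there is $\alpha\in\OO_\Sigma[\theta]$, close to each $P_v(\theta)$, that generates a prime of degree $1$ over a prime $\qq$ of $K$. By reciprocity, $\chi$ is trivial at $\qq$. Perturb the $P_v$ so that $P_v(\theta)=\alpha$, and let $P_2$ be given by $(*)$.

At a prime outside $\Sigma\cup\{\qq\}$, the fibers at all roots of $P_1$ and $P_2$ have good reduction. Indeed, $D$ is a unit at an integral root, and at a nonintegral root the quartic reduces to $f_1$. So all places outside $\Sigma$ contribute $0$ to the sums of $u$ for $P_1$ and $P_2$. The places in $\Sigma-\{\pp\}$ contribute equally to both. Comparing the contributions at $\pp$ gives $u(\Jac f_0)=0$, which proves \eqref{E:step1}.

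\smallskip
\emph{Step 2.} Consider the cubes of the curves
\[
 E_{T,b}\colon y^2=x^3-3Tx+2b,
\]
whose discriminant is $T^3-b^2$ up to an $S$-unit. They have $\ps=0$. We construct two \'etale algebras over which the sums of $d$ differ.

Let $D_1=T^3-1$, and fix a monic $P_0\in\OO_S[T]$ of degree at least $5$ with $P_0\equiv1\pmod{D_1}$. Choose a prime element $b\in\OO_S$ close to $1$ at $S$. Let $D_2=T^3-b^2$, and let $\theta$ now be a root of $D_2$. By Dirichlet's theorem, choose a prime element $\alpha_2$ of degree $1$ in the ring of $S$-integers of $K(\theta)$ that is close to $1$ at $S$ and congruent modulo $b$ to a nonsquare of $\OO_S/(b)$. Then $\alpha_2\in\OO_S[\theta]$, because the conductor of this order divides $b$.

The norm $\pi$ of $\alpha_2$ generates a prime $\pp$ of $\OO_S$. It is close to $1$ at $S$, and it is a nonsquare modulo $b$. By Hilbert reciprocity, $b$ is a nonsquare modulo $\pp$. Put
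\[
 \alpha_1=(\pi,1)\in\OO_S\times\OO_S[T]/(T^2+T+1)=\OO_S[T]/(D_1).
\]

Let $\theta_2\in\OO_{K_\pp}$ be the root of $D_2$ determined by the prime $(\alpha_2)$. Put $\tau_1=1+\pi$ and $\tau_2=\theta_2\tau_1$. For $j=1,2$, the element $\alpha_j/(T-\tau_j)$ is a unit of $\OO_{K_\pp}[T]/(D_j)$. Lift it to a monic $H_j\in\OO_{K_\pp}[T]$ of degree $\deg P_0-1$. By $(*)$ with $\Sigma=S\cup\{\pp\}$, there is a monic $Q_j\equiv\alpha_j\pmod{D_j}$ that is close to $P_0$ at $S$ and close to $(T-\tau_j)H_j$ at $\pp$.

Compare $E_{T,1}^3$ over $K[T]/(Q_1)$ with $E_{T,b}^3$ over $K[T]/(Q_2)$. The contributions of $S$ and of the archimedean places are equal, provided that $(1,Q_1)$ and $(b,Q_2)$ lie in a neighborhood of $(1,P_0)$ that was fixed in advance. Outside $S$, each variety has exactly one place of bad reduction. So (iii) gives
\[
 d(E_{\tau_1,1}^3)=d(E_{\tau_2,b}^3)\quad\text{over }K_\pp.
\]
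The unit $z=b/\theta_2$ satisfies $z^2=\theta_2$ and $z^3=b$. So $z$ is a nonsquare, and $E_{\tau_2,b}$ is the twist of $E_{\tau_1,1}$ by $z$. Since $v_\pp(\tau_1^3-1)=1$, this contradicts \eqref{E:step1}.
\end{proof}

\begin{remark}
The local terms in \cite[Corollary~12]{PS} vanish when the curve has good reduction, but not always when only its Jacobian does. For example, a genus $2$ curve contributes if the special fiber of a regular model consists of two conjugate elliptic curves crossing at one point. Theorem~\ref{T:nonlocal} does not exclude formulas in which primes of good reduction contribute in this way.
\end{remark}

\begin{thebibliography}{CKKPY20}

\bibitem[AV23]{AV} A. Abdurrahman and A. Venkatesh, \emph{Symplectic $L$-functions and symplectic Reidemeister torsion (mod squares)}, arXiv:2303.13436.

\bibitem[BK05]{BK} A. J. Berrick and M. Karoubi, \emph{Hermitian $K$-theory of the integers}, Amer. J. Math. \textbf{127} (2005), 785--823.

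\bibitem[CDH+20]{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, and W. Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.

\bibitem[Cha87]{Cha} R. Charney, \emph{A generalization of a theorem of Vogtmann}, J. Pure Appl. Algebra \textbf{44} (1987), 107--125.

\bibitem[CKKPY20]{CKKPY} H.-J. Chung, D. Kim, M. Kim, J. Park, and H. Yoo, \emph{Arithmetic Chern--Simons theory II}, $p$-adic Hodge theory, Springer, 2020; arXiv:1609.03012.

\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer-Verlag, Berlin, 1990.

\bibitem[FP78]{FP} Z. Fiedorowicz and S. Priddy, \emph{Homology of classical groups over finite fields and their associated infinite loop spaces}, Lecture Notes in Math., vol. 674, Springer, Berlin, 1978.

\bibitem[Kim15]{Kim} M. Kim, \emph{Arithmetic Chern--Simons theory I}, arXiv:1510.05818.

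\bibitem[Mor19]{Mor} A. Morgan, \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory \textbf{13} (2019), 839--899; arXiv:1706.06063.

\bibitem[Mum83]{Mum} D. Mumford, \emph{On the Kodaira dimension of the Siegel modular variety}, Algebraic geometry: open problems, Lecture Notes in Math., vol. 997, Springer, Berlin, 1983, 348--375.

\bibitem[PP26]{PP} J. Park and J. Park, \emph{Arithmetic BF theory and the Cassels--Tate pairing}, arXiv:2602.19621.

\bibitem[PR11]{PR} B. Poonen and E. Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res. Lett. \textbf{18} (2011), 1305--1318.

\bibitem[PS99]{PS} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. (2) \textbf{150} (1999), 1109--1149.

\bibitem[Qui72]{Qui} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

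\bibitem[Sal88]{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988), 505--524.

\end{thebibliography}
\end{document}
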